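\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Sp}{\mathrm{Sp}}
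\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title{The Torelli cycle is not special}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $g=7$ and every $g\geq 9$, the locus of Jacobians in $\A_g$ is not homologous to the sum of a tautological class and a cycle supported on proper special subvarieties. Hence the algebraic cohomology of $\A_g$ is not spanned by Hodge bundle classes and cycles on Shimura subvarieties. For the proof, we use the loci of abelian varieties receiving a map from a fixed abelian surface to:
\begin{itemize}
\item Construct linear forms on the pure cohomology of $\A_g$ which annihilate tautological classes and all classes supported on special subvarieties
\item Evaluate these forms on the Torelli cycle in terms of an explicit cusp form of weight $2g-2$
\item Show that the Hecke translates of the Torelli cycle span at least $\dim S_{2g-2}$ dimensions modulo the annihilated classes
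\end{itemize}
The appendix contains the required identities for Eisenstein series.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Torelli cycle}
Let $t\colon \M_g^{ct}\to\A_g$ be the Torelli map from the moduli stack of genus $g$ curves of compact type to the moduli stack of principally polarized abelian varieties. The \textit{Torelli cycle} is
$$T_g=t_*[\M_g^{ct}]\in \mathsf{CH}^*(\A_g).$$
We use the same symbol for its cohomology class. The ground field is $\CC$, and all Chow and cohomology groups have rational coefficients.

To find the class of $T_g$ is the enumerative form of the Schottky problem. The Shimura variety $\A_g$ offers two kinds of classes in which to write an answer. The \textit{tautological} classes are the polynomials in the Chern classes $\lambda_i$ of the Hodge bundle $\E$. For example, $T_4=16\lambda_1$, see \cite{Dr}. The others are carried by the \textit{special subvarieties}, the components of Hecke translates of Shimura subvarieties. These include the product loci and all Noether--Lefschetz loci. The following definition covers both kinds.

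\begin{definition}
A class in $H^*(\A_g)$ is \textit{special} if its restriction to $\A_g\setminus Y$ is tautological for some finite union $Y$ of proper special subvarieties.
\end{definition}

The special classes form a ring. It contains the class of every subvariety of a proper special subvariety, whether or not the smaller subvariety is itself special. Our main result says that this ring contains no formula for $T_g$.

\begin{theorem}\label{main}
For $g=7$ and for every $g\geq 9$, the class $T_g$ is not special.
\end{theorem}

These are exactly the genera for which the space $S_{2g-2}$ of cusp forms of weight $2g-2$ for $\mathrm{SL}_2(\Z)$ is nonzero. The whole of this space is detected.

\begin{theorem}\label{hecke}
The class $T_g$ and its Hecke translates span a subspace of dimension at least $\dim S_{2g-2}$ in the quotient of $H^*(\A_g)$ by the special classes.
\end{theorem}

Both theorems are proved in Section \ref{final}, and they imply the same statements in the Chow ring. Theorem \ref{main} also restricts possible solutions of the Schottky problem. In these genera, the Jacobian locus is not a degeneracy locus of the expected dimension for a map of automorphic vector bundles, even after finitely many proper special subvarieties are removed. Otherwise the Thom--Porteous formula would make $T_g$ special.

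\subsection{Tautological and special classes}
The tautological ring was determined by van der Geer \cite{vdG}. Canning, Molcho, Oprea and Pandharipande \cite{CMOP} constructed a projection onto it, and Faber's calculations \cite{Fa} give the projection of $T_g$ in low genus. Whether $T_g$ is tautological is asked in \cite{CMOP} and in \cite[Question 3]{Dr}.

Canning, Oprea and Pandharipande \cite{COP} showed that $[\A_1\times\A_5]$ is not tautological, and enlarged the tautological ring to a ring $\mathsf{R}^*_{\mathrm{NL}}(\A_g)$ containing the Noether--Lefschetz cycles. Iribar L\'opez \cite{IL} found nontautological Noether--Lefschetz cycles in infinitely many genera. The modularity of such cycles, conjectured in \cite{GL}, is proved in cohomology in \cite{GGI,Yao}. Intersections of $T_g$ with product loci are studied in \cite{CDF}. The nontautological classes on $\A_g$ found in these papers are all special. Theorem \ref{main} shows in particular that $T_g\notin\mathsf{R}^*_{\mathrm{NL}}(\A_g)$, and that adding further Hodge loci does not help.

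For orthogonal Shimura varieties, special cycles do generate the Hodge classes of low degree \cite{BLMM}. Some Hilbert modular surfaces have divisor classes which do not come from Hirzebruch--Zagier curves, but their algebraicity is obtained from the Lefschetz $(1,1)$-theorem \cite{MR}. We know of no earlier algebraic cycle on $\A_g$ which was shown not to be special.

\subsection{Test cycles from abelian surfaces}
Let $\Ab_g$ be a nonsingular toroidal compactification. Fix an abelian surface $B$ with a polarization of type $(1,d)$. The semiabelian varieties equipped with a polarized homomorphism from $B$ define a class
$$\C_{g,d}\in H^{4g-2}(\Ab_g),$$
see Section \ref{cycles}. Let $\sigma_k(d)=\sum_{e\mid d}e^k$. Special classes satisfy the following constraint.

\begin{theorem}\label{obstruction}
Let $g\geq 6$, and let $\alpha\in H^*(\Ab_g)$ restrict to a special class on $\A_g$. Then the function
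$$d\mapsto\int_{\Ab_g}\alpha\cdot\C_{g,d}\cdot\lambda_{g-4}\qquad(d\geq1)$$
is a linear combination of $\sigma_{2g-3}(d)$, $d\,\sigma_{2g-5}(d)$ and $d^2\sigma_{2g-7}(d)$.
\end{theorem}

On $\Mb_g$, the class $\C_{g,d}$ is the reduced Gromov--Witten class of $B$. Put
$$G_k=-\frac{B_k}{2k}+\sum_{d\geq1}\sigma_{k-1}(d)q^d,\qquad D=q\frac{d}{dq},\qquad \Phi_k=G_2G_{k-2}+\frac{DG_{k-2}}{2(k-2)}.$$

\begin{theorem}\label{formula}
For $g\geq4$,
$$\sum_{d\geq0}q^d\int_{\Mb_g}\C_{g,d}\,\lambda_{g-4}\lambda_1^2=\frac{g(g-1)(4g+3)}{216\,(2g-3)!}\,G_{2g-2}-\frac{g}{18\,(2g-5)!}\,\Phi_{2g-2}.$$
\end{theorem}

The series $\Phi_k$ is a modular form with a nonzero component along every cuspidal eigenform. So the Torelli cycle violates the constraint whenever a cusp form exists.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{cycles} constructs the classes $\C_{g,d}$ and proves their vanishing on special subvarieties.
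\item Section \ref{boundary} controls them on the boundary and proves Theorem \ref{obstruction}.
\item Section \ref{gw} proves Theorem \ref{formula}. The inputs are the holomorphic anomaly equation of Oberdieck and Pixton \cite{OP} and an evaluation of Bryan, Oberdieck, Pandharipande and Yin \cite{BOPY}.
\item Section \ref{final} deduces Theorems \ref{main} and \ref{hecke} and lists the cases left open.
\item Appendix \ref{app} contains the calculations with modular forms.
\end{itemize}

\section{Cycles of homomorphisms}\label{cycles}

Fix a level $n_0\geq3$. Let $X_g$ be a nonsingular projective toroidal compactification of the moduli space with level $n_0$ structure, with simple normal crossing boundary and an action of $\Sp_{2g}(\Z/n_0)$. Let $\Ab_g$ be the quotient stack. Its cohomology is the invariant part of $H^*(X_g)$.

We use the following facts from \cite[Chapters I, IV, VI]{FC}. There is a semiabelian scheme $\G$ over $\Ab_g$. The canonical extension $\mathcal H$ of the bundle of first homology groups is symplectic, and $\E$ is its Lagrangian subbundle $\ker(\mathcal H\to\mathrm{Lie}\,\G)$. By a \textit{stratum} we mean a component $\Sigma$ of an intersection of boundary divisors of $X_g$. Its \textit{rank} $k$ is the generic torus rank of $\G|_\Sigma$, and $\G|_\Sigma$ contains a split torus of rank $k$. Let $\Sigma^\circ\subset\Sigma$ be the locus of torus rank exactly $k$. The extension class of $\G$ defines a smooth proper map
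\begin{equation}\label{raynaud}
\pi_\Sigma\colon\Sigma^\circ\to\X_{g-k}^k
\end{equation}
to the $k$-th fiber power of the universal abelian variety. It is finite \'etale for $k=1$.

A cohomology class on a nonsingular stack is \textit{pure} if it extends to a nonsingular compactification. We repeatedly use a consequence of \cite[8.2.8]{De1}:
\begin{itemize}
\item[$(\ast)$] Let $Y$ be a closed subset of a nonsingular projective variety $M$. Suppose that $\eta\in H^*(M)$ pulls back to zero on nonsingular projective varieties surjecting onto the components of $Y$. Then $\int_M\alpha\eta$ depends only on $\alpha|_{M\setminus Y}$.
\end{itemize}

\subsection{Geometry of the cycles}

\begin{definition}
Let $(B,L)$ be a polarized abelian variety of dimension $r\leq g$. We denote by $Z(B,L)$ the stack of pairs $(s,f)$, where $s\in\Ab_g$ and $f\colon B\to\G_s$ is a homomorphism under which the principal polarization of the abelian part of $\G_s$ pulls back to $L$. Its part over $\A_g$ is $Z^\circ(B,L)$.
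\end{definition}

Let $W=\ker(H_1(B,\CC)\to\mathrm{Lie}\,B)$. On $Z(B,L)$, the map $f$ embeds $W$ as a trivial subbundle of $\E$.

\begin{lemma}\label{smooth}
The stack $Z=Z(B,L)$ is nonsingular, and $Z\to\Ab_g$ is finite, unramified and transverse to all strata. Its conormal bundle is $N_Z^\vee=W\cdot\E\subset\mathrm{Sym}^2\E$, of rank $rg-\binom r2$. As $(B,L)$ varies, the stacks $Z$ form a smooth proper family.
\end{lemma}

\begin{proof}
Near $s$, the group $H_1(\G_s)$ consists of flat sections of $\mathcal H$. So $f$ induces a flat map $\phi\colon H_1(B,\CC)\to\mathcal H$ which pulls the symplectic form back to $L$. The homomorphism $f$ deforms, uniquely, exactly where $\phi(W)\subset\E$. Thus the branch of $Z$ through $(s,f)$ has the ideal
\begin{equation}\label{ideal}
I=\big(\langle\phi(w),x\rangle \;:\; w\in W,\ x\in\E\big).
\end{equation}
Suppose $\G_s$ has torus rank $k$. A chart at $s$ is an open subset of the product of a toric variety with the space of pairs $(\tau,z)$. Here $\tau$ is the period matrix of the abelian part and $z\in(\CC^{g-k})^k$ is the extension class. The equations (\ref{ideal}) do not involve the toric factor. After a rational symplectic change of basis, they prescribe the first $r$ rows of $\tau$ and the first $r$ coordinates of each $z_i$. This gives smoothness (also in families), transversality and the codimension. The surjection $W\otimes\E\to I/I^2$ factors through $W\cdot\E$, since $W$ is isotropic, and the ranks agree.

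There are finitely many $\Sp_{2g}(\Z)$-orbits of maps $H_1(B,\Z)\to\Z^{2g}$ inducing $L$, so $Z$ has finitely many components. Properness follows from the valuative criterion, because homomorphisms of semiabelian schemes extend over a normal base \cite[I.2.7]{FC}.
\end{proof}

For an elliptic curve $E$ with the polarization of degree $d\geq1$, and a surface $(B,L)$ of type $(1,d)$, we set
$$\Theta_{g,d}=[Z(E,d)]\in H^{2g}(\Ab_g),\qquad \C_{g,d}=[Z(B,L)]\in H^{4g-2}(\Ab_g).$$
By Lemma \ref{smooth}, these classes are independent of $E$ and $(B,L)$.

Over $Z(E_1,1)$ we have $\G=E_1\times\G'$, and $Z(E_1,1)$ is a toroidal compactification $\Ab_{g-1}$ of the kind fixed above. Write $e\colon\Ab_{g-1}\to\Ab_g$ for the resulting map. The choice $B=E_1\times E_2$ gives
\begin{equation}\label{product}
\C_{g,d}=e_*\Theta_{g-1,d}.
\end{equation}
We put $\Theta_{g,0}=(-1)^g\lambda_g$, define $\C_{g,0}$ by (\ref{product}), and write $\Theta_g=\sum_{d\geq0}\Theta_{g,d}q^d$ and $\C_g=\sum_{d\geq0}\C_{g,d}q^d$.

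Let $\Lambda=\Z^{2m}$ be the standard symplectic lattice. For $0\neq v\in\Lambda$, let $N_v$ be the unipotent radical of the stabilizer of $v$ in $\Sp_{2m}$. The next count also underlies the tautological projections in \cite{IL}.

\begin{lemma}\label{volume}
For $m\geq2$, $d\geq1$ and any polynomial $P$,
$$\int_{\Ab_m}\Theta_{m,d}\,P(\lambda)=\sigma_{2m-1}(d)\int_{\Ab_{m-1}}P(\lambda).$$
\end{lemma}

\begin{proof}
A map $f\colon E\to A$ sends a fixed basis of $H_1(E,\Z)$ to vectors $v_1,v_2\in\Lambda$ with $\langle v_1,v_2\rangle=d$. Write $v_1=(d/c)v$ with $v$ primitive. The self-dual lattice $v^\perp/v$ defines a principally polarized $A'$ with $A$ isogenous to $E\times A'$. This gives a finite \'etale map
$$\rho\colon Z^\circ(E,d)\to\A_{m-1}.$$
The group $\Sp(\Lambda)$ is transitive on primitive vectors, with stabilizer $\Sp_{2m-2}(\Z)\ltimes N_v(\Z)$. The Heisenberg group $N_v(\Z)$ acts freely on $\{v_2:\langle v,v_2\rangle=c\}$ with $c^{2m-2}\cdot c$ orbits. Hence $\deg\rho=\sigma_{2m-1}(d)$. Isogenies preserve the Hodge bundle, including over the boundary, and the formula follows.
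\end{proof}

\subsection{Pullback to families}\label{families}
For a variety $S\to\Ab_g$, let $Z_S$ be the pullback of $Z$. The refined pullback of the cycle is
\begin{equation}\label{segre}
[Z_S]^{\vir}=0_{N_Z}^![C_{Z_S/S}]=\big\{c(\E^\vee)^r\cap s(C_{Z_S/S})\big\}_{\dim S-\operatorname{rank}N_Z},
\end{equation}
where $C_{Z_S/S}$ is the normal cone \cite[Chapter 6]{Ful}. This class depends only on the polarized family $\G_S$ and is compatible with pushforward along alterations of $S$. Any family of stable curves has a Torelli map to $\Ab_g$ after an alteration. So $\Theta_g$ and $\C_g$ are defined on $\Mb_{g,n}$, and they act on the cycles of any stack over it. The excess intersection formula gives
\begin{equation}\label{mult}
\Theta(\G_1\times\G_2)=\Theta(\G_1)\,\Theta(\G_2),\qquad\Theta(\mathbb G_m\times\G_2)=0.
\end{equation}
Indeed, a factor to which $E$ maps trivially contributes its Lie algebra to the excess bundle.

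\subsection{Vanishing on special subvarieties}
The first case of the next proof is a cosection argument, as in \cite{KL}.

\begin{proposition}\label{endo}
Let $S\to\Ab_g$ be a map from a connected nonsingular projective variety whose image meets $\A_g$. If $\G_S$ has an endomorphism $\epsilon\notin\Z$, then $\C_{g,d}$ pulls back to zero on $S$ for all $d\geq1$.
\end{proposition}

\begin{proof}
We may assume that the Rosati involution satisfies $\epsilon^\dagger=\pm\epsilon$, and we choose $B$ with $\mathrm{End}(B)=\Z$. Fix a connected component of $Z_S$, with local ideal $I$ as in (\ref{ideal}). By (\ref{segre}), it is enough to find a subbundle of $N_Z^\vee=W\cdot\E$ which maps to zero in $I/I^2$ and has vanishing top Chern class.

For $w,w'\in W$, the function $\langle\phi(w),\epsilon\phi(w')\rangle$ is locally constant and vanishes on $Z_S$. So it is zero. Write $\phi(w)$ and $\phi(w')$ as sums of sections of $\E$ and of $I\mathcal H$, and expand modulo $I^2$. We find that
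$$\nu(w,w')=w\cdot\epsilon w'-w'\cdot\epsilon^\dagger w\in W\cdot\E$$
maps to zero in $I/I^2$. By rigidity of homomorphisms, one of the following cases holds on the whole component.

\textbf{Case 1:} $\epsilon\phi$ is not a rational multiple of $\phi$. If $\epsilon^\dagger=-\epsilon$, then $\epsilon\phi$ is injective because $B$ is simple. So $\nu(w,w)=2w\cdot\epsilon w$ vanishes nowhere for $w\neq0$. If $\epsilon^\dagger=\epsilon$, take a basis $w,w'$ of $W$. Should $\nu(w,w')$ vanish at a point, unique factorization would force $\epsilon$ to act on $W$ by a scalar. Then $\epsilon$ would preserve $\phi H_1(B,\Q)$ and its Hodge structure, and so act on it by a rational number, which is excluded. In both situations we obtain a trivial line subbundle.

\textbf{Case 2:} $\epsilon\phi=c\phi$ with $c\in\Q$. The subbundle $\E'=(\epsilon-c)^\dagger\E$ is the Hodge bundle of a nonzero isogeny factor. It is identically orthogonal to $\phi H_1(B)$, on which the symplectic form is nondegenerate. So $W\otimes\E'$ is a subbundle of $W\cdot\E$ mapping to zero in $I/I^2$. Its top Chern class $c_{\mathrm{top}}(\E')^2$ vanishes by Mumford's relation $c(\E')c(\E'^\vee)=1$, see \cite{vdG}.
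\end{proof}

\begin{lemma}\label{small}
Let $Y\subsetneq\A_g$ be a special subvariety whose very general member has endomorphism ring $\Z$. Then $\dim Y\leq2g$.
\end{lemma}

\begin{proof}
The generic Hodge group is semisimple and acts irreducibly on $V=H_1(A,\CC)$. Write its complex Lie algebra as a sum of simple factors $\mathfrak m_i$, so that $V=\bigotimes V_i$. The Hodge grading has only two weights, so it comes from a single factor $\mathfrak m_1$, and $\dim Y=\dim\mathfrak m_1^{-1,1}$. By minimality of the Hodge group, the factors are Galois conjugate. Hence all $V_i$ have the same dimension. If there are at least two factors, then $\dim Y\leq(\dim V_1)^2/4\leq g/2$.

If there is one factor, Satake's classification \cite[1.3.9]{De2} leaves three possibilities for $V$:
\begin{itemize}
\item The standard representation of a classical group
\item An exterior power of the standard representation of $\mathrm{SU}(n,1)$
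\item A spin or half-spin representation of $\mathrm{Spin}(n,2)$
\end{itemize}
The first is impossible, since $V$ is symplectic and $Y\neq\A_g$. In the other two, $\dim Y=n\leq\dim V=2g$.
\end{proof}

\begin{corollary}\label{specvan}
Let $g\geq6$ and let $Y\subsetneq\A_g$ be a special subvariety. There is a nonsingular projective variety surjecting onto the closure of $Y$ on which $\C_{g,d}\lambda_{g-4}$ vanishes for all $d\geq1$.
\end{corollary}

\begin{proof}
An extra endomorphism of the very general member is defined over an alteration and extends over its boundary, so Proposition \ref{endo} applies. If there is none, the codimension $3g-5$ of the class exceeds $\dim Y$ by Lemma \ref{small}.
\end{proof}

\section{Contributions from the boundary}\label{boundary}

\subsection{Restriction to a fixed elliptic factor}
We show that pure classes become tautological when an elliptic factor is held fixed. The restriction map factors through the stabilizer of any vector in the homology of that factor, and we compare two such factorizations. A factorization through a larger subgroup is used to kill unstable cohomology of mapping class groups in \cite{CFP}.

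Let $m\geq2$, $V=\Lambda\otimes\Q$ and $\Gamma=\Sp(\Lambda)$. For a symplectic plane $H\subset V$, let $\Gamma_H\subset\Sp(H^\perp)$ be the subgroup of $\Gamma$ fixing $H$ pointwise. Each component of $Z^\circ(E,d)$ is a classifying space for some $\Gamma_H$.

\begin{lemma}\label{twisted}
For a nontrivial irreducible algebraic representation $M$ of $\Sp(V)$, the restriction $H^*(\Gamma,M)\to H^*(\Gamma_H,M)$ is zero.
\end{lemma}

\begin{proof}
For $0\neq v\in H$, the restriction factors through $\Gamma_H\ltimes N_v(\Z)$. By the theorem of Nomizu and van Est \cite[Chapter VII]{Ra}, the cohomology of this group is the hypercohomology of $\Gamma_H$ with values in the Lie algebra complex $C^\bullet=C^\bullet(\mathrm{Lie}\,N_v,M)$. Restriction to $\Gamma_H$ is induced by the projection $C^\bullet\to C^0=M$.

Now $C^\bullet$ is a complex of algebraic representations of the reductive group $\Sp(H^\perp)$. It is therefore the direct sum of its cohomology and a contractible complex. So the image of the restriction lies in the summand $H^*(\Gamma_H,M^{N_v})$.

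If $v,v'$ is a basis of $H$, then $N_v$ and $N_{v'}$ are opposite unipotent radicals and generate $\Sp(V)$. Thus $M^{N_v}\cap M^{N_{v'}}=0$. By semisimplicity, $M^{N_v}\oplus M^{N_{v'}}$ is an $\Sp(H^\perp)$-summand of $M$. So the two summands of $H^*(\Gamma_H,M)$ containing the image meet in zero.
\end{proof}

\begin{lemma}\label{untwisted}
For a pure class $\alpha\in H^*(\A_m)$, there is a polynomial $P$ such that $\alpha$ pulls back to $P(\lambda)$ on $Z^\circ(E,d)$ for all $d\geq1$.
\end{lemma}

\begin{proof}
Let $\alpha'$ be the pullback of $\alpha$ to $Z^\circ(E,1)=\A_{m-1}$. For a primitive $v\in H\cap\Lambda$, let $\Lambda_v\subset H^\perp$ be the projection of $v^\perp\cap\Lambda$. This is a self-dual lattice preserved by $\Gamma_H$. We claim that
\begin{equation}\label{claim}
\alpha|_{\Gamma_H}\text{ is the restriction of }\alpha'\in H^*(\Sp(\Lambda_v)).
\end{equation}
Choose a plane $H_0\ni v$ with $H_0\cap\Lambda$ self-dual, and $n\in N_v(\Q)$ with $nH_0=H$. Enlarge $N_v(\Z)$ by a finite index to a group $N'$ which contains $n$ and is normalized by $\Gamma_{H_0}$. The rational cohomology of $N'$ and $N_v(\Z)$ agrees. So $\alpha$ extends from the stabilizer $\Gamma_{H_0}\ltimes N_v(\Z)$ of $v$ to $\Gamma_{H_0}\ltimes N'$. In this group, $n$ conjugates $\Gamma_H$ into $\Gamma_{H_0}$, compatibly with the actions on $v^\perp/v$. This proves (\ref{claim}). In particular, $\alpha$ pulls back to $\rho^*\alpha'$ on $Z^\circ(E,d)$. It remains to show that $\alpha'$ is tautological.

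Choose $H$ such that $H\cap\Lambda$ has a basis $v,v'$ with $\langle v,v'\rangle=2$. The self-dual lattices containing $H^\perp\cap\Lambda$ correspond to the lines in $(H\cap\Lambda)/2$, and $\Lambda_v$ corresponds to the line of $v$. So $\Lambda_v\neq\Lambda_{v'}$. By (\ref{claim}), the two pullbacks of $\alpha'$ to the Hecke correspondence defined by this pair of lattices agree. Hence $\mathsf H\alpha'=\deg(\mathsf H)\alpha'$, where $\mathsf H$ is the Hecke operator of some $\gamma\in\Sp_{2m-2}(\Q)\setminus\Sp_{2m-2}(\Z)$.

The $L^2$ harmonic forms on $\A_{m-1}$ compute the intersection cohomology of the Satake compactification \cite{Lo,SS}, which surjects onto the pure cohomology. The operator $\mathsf H$ is self-adjoint on these forms. So $\alpha'$ is represented by a harmonic form $\omega$ with $\mathsf H\omega=\deg(\mathsf H)\omega$. This writes $\omega$ as an average of translates, all of the same norm as $\omega$ on a common finite cover. All the translates must then equal $\omega$.

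The group generated by $\Sp_{2m-2}(\Z)$ and $\gamma$ has unbounded denominators. It contains a lattice with infinite index and is therefore not discrete. Being Zariski dense, it is dense in $\Sp_{2m-2}(\mathbb R)$. So $\omega$ is an invariant form, that is, a polynomial in the Chern forms of $\E$.
\end{proof}

Multiplication by integers gives a decomposition of $H^*(\X_m^k)$ into the groups $H^i(\A_m,\bigwedge^jV^{\oplus k})$. It is compatible with products, base change and weights \cite{DM}. We call the classes with $i=0$ \textit{vertical}. For $k=1$ they are the polynomials in the theta class $\theta$, and $\theta^m/m!$ is the class of the zero section. Applying the two lemmas to the irreducible summands of $\bigwedge^jV^{\oplus k}$ gives:

\begin{corollary}\label{restrict}
Let $\alpha\in H^*(\X_m^k)$ be pure. There is a class $\sum_i\tau_iP_i(\lambda)$, with $\tau_i$ vertical, which agrees with $\alpha$ over $Z^\circ(E,d)$ for all $d\geq1$.
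\end{corollary}

\subsection{Strata of rank at least $2$}
For the rest of this section, let $g\geq6$.

\begin{proposition}\label{ranktwo}
On a stratum $\Sigma\subset X_{g-1}$ of rank $k\geq2$, we have for $d\geq1$
$$\Theta_{g-1,d}\,\lambda_{g-4}=d^2\sigma_{2g-7}(d)\,\Theta_{g-1,1}\,\lambda_{g-4}.$$
\end{proposition}

\begin{proof}
By transversality, $\Theta_{g-1,d}|_\Sigma$ is the class of the pullback $Z_\Sigma$ of $Z(E,d)$. On $Z_\Sigma$, the torus and $E$ give trivial subquotients of $\E$ of total rank $k+1$. So $\lambda_{g-4}$ vanishes there if $k\geq3$.

Let $k=2$ and $m=g-3$. We pair with an arbitrary class $b\in H^*(\Sigma)$. A homomorphism $f\colon E\to A$ lifts to the extension with class $(x_1,x_2)\in A^2$ exactly when $\hat f(x_1)=\hat f(x_2)=0$, where $\hat f\colon A\to E$ is the dual map. The lift is unique. So over $\Sigma^\circ$, the variety $Z_\Sigma$ is the pullback under (\ref{raynaud}) of the group scheme $(\ker\hat f)^2$ over $Z^\circ(E,d)\to\A_m$.

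Resolve the resulting rational map from $Z_\Sigma$ to $Z(E,d)\to\Ab_m$, and let $b_d$ be the pushforward of $b$. Then
$$\int_\Sigma b\,\Theta_{g-1,d}\,\lambda_{g-4}=\int_{Z(E,d)}b_d\,\lambda_{m-1}.$$
The class $\lambda_{m-1}$ vanishes on the boundary divisors of $Z(E,d)$, by the same count of trivial subquotients. By $(\ast)$, only the restriction of $b_d$ to $Z^\circ(E,d)$ matters. This restriction is the fiber integral of
$$(\pi_{\Sigma*}b)\cdot\hat f_1^*[0]\cdot\hat f_2^*[0],$$
where $\hat f_i$ is $\hat f$ applied to $x_i$. By Corollary \ref{restrict}, we may replace the pure class $\pi_{\Sigma*}b$ by $\sum\tau_iP_i(\lambda)$, independently of $d$.

The class $\hat f^*[0]$ lies in the summand $H^0(Z^\circ(E,d),\bigwedge^2V)$. It is $d$ times the component of $\theta$ along the plane $f_*H_1(E,\Q)$. Since $\Sp(V)$ is transitive on symplectic planes and fixes $\tau_i$, the fiber integral of $\tau_i\hat f_1^*[0]\hat f_2^*[0]$ is $d^2$ times a constant depending only on $\tau_i$. Thus $b_d$ restricts to $d^2P(\lambda)$ with $P$ independent of $d$. Lemma \ref{volume} now shows that the pairing is proportional to $d^2\sigma_{2m-1}(d)$.
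\end{proof}

\subsection{Strata of rank $1$}

\begin{proposition}\label{rankone}
Let $(c_d)_{d\geq1}$ be a finitely supported sequence with
$$\sum_dc_d\,d\,\sigma_{2g-5}(d)=\sum_dc_d\,d^2\sigma_{2g-7}(d)=0.$$
Then $\eta=\sum_dc_d\,\C_{g,d}\lambda_{g-4}$ vanishes on every boundary divisor of $X_g$.
\end{proposition}

\begin{proof}
By (\ref{product}), $\eta=e_*\xi$ with $\xi=\sum c_d\Theta_{g-1,d}\lambda_{g-4}$. Proposition \ref{ranktwo} shows that $\xi$ vanishes on all strata of rank at least $2$. Since $e$ is transverse to the strata, so does $\eta$.

Let $\Sigma$ be the disjoint union of the divisors of rank $1$, and let $\Sigma'$ be its pullback under $e$. As $\eta$ is invariant under $\Sp_{2g}(\Z/n_0)$, it suffices to show that $\int_\Sigma b\eta=\int_{\Sigma'}b\xi$ vanishes for invariant $b\in H^*(\Sigma)$.

By $(\ast)$, the last integral depends only on the restriction of $b$ to the rank $1$ locus $\Sigma'^\circ$, which is a finite \'etale cover of $\X_{g-2}$. By invariance, $b|_{\Sigma^\circ}$ comes from a pure class on $\X_{g-1}$. We are restricting it along $(A,x)\mapsto(E_1\times A,(0,x))$. So Corollary \ref{restrict} with $d=1$ gives
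$$b|_{\Sigma'^\circ}=\sum_{j=0}^{g-2}\theta^jP_j(\lambda).$$
We may extend each term to $\Sigma'$ as we like.

For $j=g-2$, use the closure of the preimage of the zero section. Over it the semiabelian variety has a factor $\mathbb G_m$, so the contribution vanishes by (\ref{mult}).

For $j\leq g-3$, use any extension of $\theta$. Over $\Sigma'^\circ$, the cycle $\Theta_{g-1,d}$ is the pullback of the group scheme $\ker\hat f$ over $Z^\circ(E_2,d)\to\A_{g-2}$. The fibers have dimension $g-3$, and the $\lambda$ classes are pulled back from the compactified base. So the contribution vanishes for $j<g-3$. For $j=g-3$ we have $\int_{\ker\hat f}\theta^{g-3}=(g-3)!\,d$. By Lemma \ref{volume}, the contribution is a multiple of $\sum c_d\,d\,\sigma_{2g-5}(d)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $(c_d)$ be a finitely supported sequence orthogonal to the three given functions, and define $\eta$ as in Proposition \ref{rankone}. We must show that $\int\alpha\eta=0$. Suppose $\alpha=P(\lambda)$ on $\A_g\setminus Y$, where $Y$ is a finite union of proper special subvarieties. By Corollary \ref{specvan} and Proposition \ref{rankone}, we can apply $(\ast)$ to the union of the boundary and the closure of $Y$. Together with (\ref{product}) and Lemma \ref{volume}, this gives
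$$\int_{\Ab_g}\alpha\eta=\int_{\Ab_g}P(\lambda)\eta=\sum_dc_d\,\sigma_{2g-3}(d)\int_{\Ab_{g-2}}P(\lambda)\lambda_{g-4}=0.\qedhere$$
\end{proof}

\section{Intersection with the Torelli cycle}\label{gw}

\subsection{Gromov--Witten classes}
For a stable curve $C$, homomorphisms $B\to\mathrm{Pic}^0(C)$ correspond to maps $a\colon C\to\hat B$ up to translation. The induced polarization is the curve class $a_*[C]\in H_2(\hat B)=H^2(B)$. So the pullback of $Z(B,L)$ to $\Mb_{g,n}$ is the space of stable maps to $\hat B$ modulo translation. Its obstruction bundle relative to $\Mb_{g,n}$ is $\E^\vee\otimes\mathrm{Lie}\,\hat B$, from which the reduced theory of a surface removes a trivial line. The (reduced) virtual class is therefore given by (\ref{segre}), see \cite{Si}. For related comparisons, see \cite{GL,CDF}.

We take $B=\hat B=E_1\times E_2$, so that $a=(a_1,a_2)$ has degrees $(1,d)$. Let $\sa_{ij}$ and $\sbb_{ij}$ be the pullbacks of the point classes of $E_1$ and $E_2$ under $a(x_i)-a(x_j)$. We write $\C_g[\gamma]$ or $\Theta_h[\gamma]$ when the virtual class is capped with $\gamma$ before being pushed forward to the moduli space of pointed curves.

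Let $\cQ_{g,n}$ be the space of degree $1$ stable maps to $E_1$ modulo translation. Its curves consist of $E_1$ with contracted tails, and $\mathrm{Pic}^0=E_1\times\mathcal P$, where $\mathcal P$ is the Jacobian of the tails. By (\ref{product}), $\C_g$ is the pushforward of $\Theta(\mathcal P)\cap[\cQ_{g,n}]^{\vir}$.

Let $\iota$ glue the last two markings. On $\Mb_{h,2}$, put
$$\vartheta=\tfrac12(\psi_1+\psi_2-\delta_{1|2}),$$
where $\delta_{1|2}$ is the divisor of nodes separating the markings. Let $\dd=\partial/\partial G_2$ act on the ring $\Q[G_2,G_4,G_6]$ of quasimodular forms. In weight $k$ we have $\dd D-D\dd=-2k$.

We quote two results. The first is the case of one and two point insertions in \cite[Theorems 2 and 3, Corollary 1]{OP}. We have simplified it using (\ref{mult}) and the vanishing of the Gromov--Witten classes of an elliptic curve with only unit insertions.

\begin{theorem}[Oberdieck--Pixton]\label{HAE}
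The series $\Theta_h$ and $\Theta_h[\sbb_{12}]$ are quasimodular forms of weights $2h$ and $2h+2$ with values in $H^*(\Mb_{h,2})$. They satisfy
$$\dd\,\Theta_h=\iota_*\Theta_{h-1},\qquad\dd\,\Theta_h[\sbb_{12}]=\iota_*\Theta_{h-1}[\sbb_{12}]-4\vartheta\,\Theta_h.$$
\end{theorem}

\begin{theorem}[Bryan--Oberdieck--Pandharipande--Yin]\label{BOPY}
For $h\geq1$,
$$\int_{\Mb_{h+1}}\C_{h+1}\,\lambda_{h-1}=\frac{2}{(2h)!}\,G_{2h}.$$
\end{theorem}

For $d\geq1$ this is \cite[Theorem 1(i)]{BOPY}, where curves are counted in a fixed linear system, which multiplies the count by $d^2$. The constant terms agree because both sides are quasimodular of weight $2h>0$, by the first step of the next proof.

\subsection{A relation on $\Mb_{g,2}$}
We combine the anomaly equation with monodromy invariance. Oberdieck uses this combination for K3 surfaces in \cite{Ob}.

\begin{proposition}\label{relation}
For $g\geq3$,
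$$\vartheta\,\C_g=g\,\C_g[\sa_{12}]+\tfrac14\,\iota_*\big(\C_{g-1}[\sbb_{12}\sa_{34}]-D\,\C_{g-1}[\sa_{12}\sa_{34}]\big).$$
\end{proposition}

\begin{proof}
The stack $\cQ_{g,2}$ is covered by finitely many products $\cQ'=M'\times\prod_i\Mb_{h_i,n_i}$. Here $M'$ is the fiber of some $\Mb_{1,k}\to\Mb_{1,1}$ over $E_1$, and the other factors parametrize the tails. The virtual class is a sum of pushforwards of cycles on these products. On each $\cQ'$, replace the genus $1$ part by a fixed rational curve and stabilize. This defines a map $\cQ'\to\Mb_{g-1,2}$ along which $\Theta(\mathcal P)$ and $\Theta(\mathcal P)[\sbb_{12}]$ are pulled back. In particular, for every $g\geq2$, the series $\C_g$ and $\C_g[\sa_{12}]$ are quasimodular of weight $2g-2$.

Under gluing at separating nodes, $\vartheta$ pulls back to the sum of the classes $\vartheta$ on the pieces traversed by the path from $x_1$ to $x_2$. A rational piece contributes $0$, and $M'$ contributes $\sa_{12}$. So the class $\vartheta$ of $\Mb_{g-1,2}$ pulls back to $\vartheta-\sa_{12}$ on $\cQ'$.

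The nonseparating nodes of both families over $\cQ'$ are those of the tails. By the splitting axiom, $\iota^![\cQ_{g,2}]^{\vir}$ pushes forward to $\sa_{34}\cap[\cQ_{g-1,4}]^{\vir}$. Thus Theorem \ref{HAE} gives
\begin{equation}\label{two}
\begin{aligned}
\dd\,\C_g[\sa_{12}]&=\iota_*\C_{g-1}[\sa_{12}\sa_{34}],\\
\dd\,\C_g[\sbb_{12}]&=\iota_*\C_{g-1}[\sbb_{12}\sa_{34}]-4\vartheta\,\C_g+4\,\C_g[\sa_{12}].
\end{aligned}
\end{equation}

For $d\geq1$, consider the linear map on $H^2(\hat B)$ sending $\gamma$ to $\C_{g,d}[(a(x_1)-a(x_2))^*\gamma]$. It is invariant under the monodromy group of $(B,L)$, which is Zariski dense in $\Sp_4$. So it depends only on the degree of $\gamma$ on the curve class. For $d=0$ we have $\sbb_{12}=0$. Hence
$$\C_g[\sbb_{12}]=D\,\C_g[\sa_{12}].$$
Apply $\dd$ to this equation, and use (\ref{two}) and $\dd D=D\dd-4(g-1)$.
\end{proof}

\subsection{A recursion for Hodge integrals}
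Let $\mu=c(\E)e^{s\lambda_1}$, and put
$$F_h=\int_{\Mb_{h+1}}\C_{h+1}\,\mu,\qquad U=\sum_{h\geq1}2h\,F_h\,z^{2h}.$$
We write $[\ \cdot\ ]_h$ for the coefficient of $z^{2h}$.

\begin{lemma}\label{square}
We have $\int_{\Mb_{h+1,2}}\C_{h+1}[\sa_{12}]\,\psi_1\psi_2\,\mu=[U^2]_h$.
\end{lemma}

\begin{proof}
Let $\mathsf p$ be the point class of $E_1$, and set
$$I_{ij}=\sum_{h\geq0}z^{2h}\int_{[\Mb_{h+1,2}(E_1,1)]^{\vir}}\psi_1^i\psi_2^j\,\mathrm{ev}_1^*\mathsf p\,\mathrm{ev}_2^*\mathsf p\;\Theta(\mathcal P)\,\mu.$$
We must show that $I_{11}=U^2$. Degenerate $E_1$ to $\mathbb P^1\cup E_1\cup\mathbb P^1$, with one point condition on each rational component. In degree $1$, each term of the degeneration formula \cite{Li} has three connected curves joined at two separating nodes. The class $z^{2h}\Theta(\mathcal P)\mu$ is the product of the corresponding classes of their tails, by (\ref{mult}). So $I_{ij}=M_iMM_j$ for some series $M$ and $M_i$. In particular, $I_{11}I_{00}=I_{01}^2$.

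By the divisor equation, a marking without a $\psi$ class can be dropped. The remaining point condition fixes the translation and leaves an integral over $\cQ_{h+1,1}$. For $I_{00}$, only $h=0$ contributes, since otherwise the integrand is pulled back from $\cQ_{h+1,0}$. So $I_{00}=1$. The dilaton equation gives $I_{01}=U$.
\end{proof}

\begin{proposition}\label{recursion}
For $h\geq2$,
$$12(2h+1)\,\partial_sF_h=(h+1)\big([U^2]_h+2DF_{h-1}\big).$$
\end{proposition}

\begin{proof}
Let $g=h+1$. We multiply Proposition \ref{relation} by $\psi_1\psi_2\mu$ and integrate. We will need two integrals over the fibers of the maps forgetting the markings. Since $a$ extends continuously to nearby fibers of the universal curve, these can be computed on a smooth curve $C$ with a continuous map to $B$ in the class $\beta=[E_1]+d[E_2]$. We have
$$\int_{C^2}\sa_{12}\sbb_{12}=\beta^2=2d,\qquad\sa_{12}^2=0.$$

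\textbf{The left side.} The series $\C_g$ vanishes on all separating boundary divisors. This follows from Proposition \ref{endo} for $d\geq1$, and then from quasimodularity for $d=0$. So we can replace $\vartheta\psi_1\psi_2$ by $\psi_1^2\psi_2$, which pushes forward to
$$(2g-1)\kappa_1=(2g-1)(12\lambda_1-\delta).$$
Only the part $\frac12\iota_*1$ of the boundary class $\delta$ contributes. The splitting axiom gives $\iota^*\C_g=\C_{g-1}[\sa_{12}\sbb_{12}]$. So the left side equals
$$(2h+1)(12\,\partial_sF_h-DF_{h-1}).$$

\textbf{The right side.} The first term gives $(h+1)[U^2]_h$ by Lemma \ref{square}. For the second, put $\gamma_{12}=\sbb_{12}-d\,\sa_{12}$. We need the integral of $\gamma_{12}\sa_{34}\psi_1\psi_2$ over the fiber of $\Mb_{h,4}\to\Mb_h$ at $C$. The class $\gamma_{12}$ annihilates every class supported where $x_1=x_2$. Away from that locus, $\psi_1\psi_2$ pushes forward to the class
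$$(K_1+\Delta_{13}+\Delta_{14})(K_2+\Delta_{23}+\Delta_{24})$$
on $C^4$, where $K_i$ are the canonical classes and $\Delta_{ij}$ the diagonals. The terms containing some $K_i$ contribute zero, because $\gamma_{12}$ has degree $0$ on both rulings of $C^2$. The terms $\Delta_{1j}\Delta_{2j}$ are supported where $x_1=x_2$. The two remaining terms contribute $\int_{C^2}\gamma_{12}\sa_{12}=2d$ each. So the second term gives $\frac14\cdot4DF_{h-1}$.

Equating the two sides proves the recursion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Primes denote derivatives in $s$ at $s=0$. By Theorem \ref{BOPY},
$$U|_{s=0}=u:=\sum_{h\geq1}\frac{2G_{2h}}{(2h-1)!}z^{2h}.$$
We have $F_1'=0$ for dimension reasons. Proposition \ref{recursion} and Lemma \ref{identities}(i) give
\begin{equation}\label{first}
F_h'=\frac{h+1}{6\,(2h-1)!}\,G_{2h}\qquad(h\geq2).
\end{equation}
With $\mathsf k=z\partial_z$, this says that $U'=\frac1{24}\mathsf k(\mathsf k+2)u-\frac23G_2z^2$. For $h\geq3$, Lemma \ref{identities}(ii) then gives
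$$[uU']_h=\frac{h(2h+1)(4h+7)}{36\,(2h-1)!}G_{2h}-\frac{2h+1}{3\,(2h-3)!}G_2G_{2h-2}-\frac{2h^2+1}{6\,(2h-2)!}DG_{2h-2}.$$
Differentiating the recursion and using (\ref{first}) again, we obtain
$$F_h''=\frac{h+1}{6(2h+1)}\big([uU']_h+DF_{h-1}'\big)=\frac{h+1}{6}\left(\frac{h(4h+7)}{36\,(2h-1)!}G_{2h}-\frac{\Phi_{2h}}{3\,(2h-3)!}\right).$$
For $h=g-1$, the left side is $\int_{\Mb_g}\C_g\lambda_{g-4}\lambda_1^2$.
\end{proof}

\begin{remark}
The constant terms allow an independent check. The class $\C_{g,0}$ vanishes on the boundary of $\Mb_g$, so it computes ratios in the one-dimensional group $\mathsf R^{g-2}(\M_g)$. Our formulas give
$$\lambda_1\lambda_2=\tfrac{10}{3}\lambda_3\ \text{ on }\M_5,\qquad\lambda_1^2\lambda_3=\tfrac{22337}{691}\lambda_5\ \text{ on }\M_7.$$
The same ratios follow from Faber's tautological projections of $T_5$ and $T_7$, as listed in \cite[Section 1.2]{Dr}.
\end{remark}

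\section{The Torelli cycle modulo special classes}\label{final}

\subsection{The Torelli cycle and its Hecke translates}
Assume that $S_{2g-2}\neq0$. Let $\overline T_g$ be the closure of the Torelli cycle in $\Ab_g$. By Theorem \ref{formula} and Lemma \ref{rankin}, we have for $d\geq1$
\begin{equation}\label{eigen}
J(d):=\int_{\Ab_g}\overline T_g\,\lambda_1^2\,\C_{g,d}\,\lambda_{g-4}=c_0\,\sigma_{2g-3}(d)+\sum_fc_f\,a_d(f),
\end{equation}
where $f=\sum a_d(f)q^d$ runs over the normalized eigenforms in $S_{2g-2}$, and every $c_f$ is nonzero.

On any cofinite set of primes $l$, the functions $l\mapsto a_l(f)$ and $l\mapsto l^j$ are linearly independent. Indeed, they are the traces of Frobenius in pairwise nonisomorphic irreducible Galois representations \cite{Ri}, and the Chebotarev theorem applies.

\begin{proof}[Proof of Theorem \ref{main}]
If $T_g$ is special, then so is $T_g\lambda_1^2$. By Theorem \ref{obstruction}, $J(l)$ is then a polynomial in the prime $l$. This contradicts (\ref{eigen}).
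\end{proof}

For a prime $p\nmid n_0$, call two self-dual lattices $\Lambda,\Lambda'$ in $\Q^{2g}$ \textit{neighbors} if $[\Lambda:\Lambda\cap\Lambda']=p$. Let $\mathsf H_p$ be the symmetric Hecke correspondence so defined. A common refinement of cone decompositions extends it to a correspondence on $\Ab_g$ which commutes with the $\lambda$ classes.

\begin{lemma}\label{neighbors}
There are constants $x_p>0$ and $y_p$ such that $\mathsf H_p\C_{g,d}=x_p\C_{g,pd}+y_p\C_{g,d}$ for all $d$ prime to $p$.
\end{lemma}

\begin{proof}
The local equations of $Z(B,L)$ do not involve the toric coordinates. So its pullback to the compactified correspondence has no component in the boundary, and it is enough to compare cycles on $\A_g$.

Let $H=H_1(B,\Z)\subset\Lambda$. As $p\nmid d$, it is an orthogonal summand at $p$. Every neighbor has the form
$$\Lambda'=\{x\in\Lambda:\langle x,v\rangle\in p\Z\}+\Z\,v/p$$
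with $v$ primitive. Let $H'\subset H\otimes\Q$ be the lattice which equals $H$ away from $p$ and is saturated in $\Lambda'$ at $p$. Decomposing $v$ along the summand $H$, we find three possibilities:
\begin{itemize}
\item If $v\in H^\perp$ modulo $p$, then $H'=H$.
\item If $v\in H$ modulo $p$, then $H'$ is a neighbor of $H$ at $p$.
\item Otherwise, $H'$ has index $p$ in $H$.
\end{itemize}
The lattice $H'$ defines a polarized surface $B'$ and a map $f'\colon B'\to A'$ which is injective on $p$-torsion. The type of $B'$ is $(1,d)$ in the first two cases and $(1,pd)$ in the third.

Conversely, fix $H'$ and such a pair $(A',f')$. By Witt's theorem over $\Z_p$, the number of lattices $\Lambda$ giving rise to it depends only on $p$, $g$ and the case. It is positive in the third case. In that case, a map from $B'$ which is not injective on $p$-torsion factors through exactly one of $p+1$ quotients of type $(1,d)$. Summing over $H'$, we see that $\mathsf H_p\C_{g,d}$ is a positive multiple of $\C_{g,pd}-(p+1)\C_{g,d}$ plus a multiple of $\C_{g,d}$. Both coefficients are independent of $d$.
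\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
Put $\mathsf T_p=(\mathsf H_p-y_p)/x_p$. For a prime $l\neq p$, Lemma \ref{neighbors} gives
$$\int_{\Ab_g}(\mathsf T_p\overline T_g)\,\lambda_1^2\,\C_{g,l}\,\lambda_{g-4}=J(pl).$$
Let $r=\dim S_{2g-2}$, and choose primes $p_1,\dots,p_r$ for which the matrix $(a_{p_i}(f))$ is invertible. Suppose that $\sum_ib_i\mathsf T_{p_i}T_g$ is special. By Theorem \ref{obstruction} and (\ref{eigen}), the function
$$l\mapsto\sum_fc_f\Big(\sum_ib_i\,a_{p_i}(f)\Big)a_l(f)$$
is a polynomial in $l$ for almost all primes $l$. So every inner sum vanishes, and all $b_i$ are zero.
\end{proof}

\subsection{Outlook on the remaining genera}
For $g\leq5$, the pure cohomology of $\A_g$ is tautological \cite{HT}, so $T_g$ is special. For $g=6$ and $g=8$ there is no cusp form of weight $2g-2$, and our argument decides nothing. We leave two questions open.
\begin{itemize}
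\item[]\textbf{Question 1:} Are $T_6$ and $T_8$ special?
\item[]\textbf{Question 2:} Is the bound in Theorem \ref{hecke} an equality for large $g$?
\end{itemize}

\appendix
\section{Identities for Eisenstein series}\label{app}

Let $u$ and $\mathsf k$ be as in the proof of Theorem \ref{formula}. In this appendix, primes denote derivatives in $z$. The series $A=(1-u)/z$ is the logarithmic derivative of the odd Jacobi theta function, and $-A'-2G_2$ is the Weierstrass function $\wp$, see \cite{Za}. The heat equation and the differential equation of $\wp$ read
\begin{equation}\label{classical}
A^2=-A'-6G_2+R,\qquad(A')^2=-\tfrac16A'''-4G_2A'+c,
\end{equation}
where $R=-\sum_{j\geq1}\frac{4DG_{2j}}{(2j)!}z^{2j}$ and $c$ is independent of $z$.

\begin{lemma}\label{identities}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For $h\geq2$,
$$[u^2]_h=\frac{2(2h+1)}{(2h-1)!}G_{2h}-\frac{4}{(2h-2)!}DG_{2h-2}.$$
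\item For $h\geq3$, the coefficient $[u\cdot\mathsf k(\mathsf k+2)u]_h$ equals
$$\frac{2h(2h+1)(4h+7)}{3\,(2h-1)!}G_{2h}-\frac{8}{(2h-4)!}G_2G_{2h-2}-\frac{4(2h^2+1)}{(2h-2)!}DG_{2h-2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{classical}), $u^2=1-2zA-z^2A'-6G_2z^2+z^2R$, which gives (i). Next, $u\cdot\mathsf k(\mathsf k+2)u$ equals
$$-3zA-5z^2A'-z^3A''+3z^2A^2+\tfrac52z^3(A^2)'+\tfrac12z^4(A^2)''-z^4(A')^2.$$
By (\ref{classical}), up to multiples of $z^2$ and $z^4$ this is
$$\big({-3zA}-8z^2A'-\tfrac72z^3A''-\tfrac13z^4A'''\big)+4G_2z^4A'+\big(3z^2R+\tfrac52z^3R'+\tfrac12z^4R''\big).$$
The coefficients of $z^{2h}$ in these three groups are the three terms of (ii).
\end{proof}

\begin{lemma}\label{rankin}
For even $k\geq12$, the series $\Phi_k$ is a modular form of weight $k$. Its Petersson product with every normalized eigenform $f\in S_k$ is nonzero.
\end{lemma}

\begin{proof}
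We have $\dd\Phi_k=G_{k-2}-G_{k-2}=0$, so $\Phi_k$ is modular. Let $y$ be the imaginary part of the modular variable, and put $G_2^*=G_2+\frac1{8\pi y}$. Then
$$\Phi_k=G_2^*G_{k-2}+\frac1{2(k-2)}\Big(D-\frac{k-2}{4\pi y}\Big)G_{k-2}.$$
The second summand is in the image of the Maass raising operator, so it is orthogonal to $f$. By Rankin's unfolding of $G_{k-2}$, the product of $f$ with the first summand is a nonzero multiple of
$$\sum_{n\geq1}\frac{a_n(f)\sigma_1(n)}{n^{k-1}}=\frac{L(f,k-1)L(f,k-2)}{\zeta(k-2)}.$$
Since $k-2>k/2+1$, all three Euler products converge absolutely and are nonzero.
\end{proof}

\end{document}
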